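\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\sR}{\mathsf R}

\begin{document}

\title[Collisions in a viscous fluid]{Collisions of rigid bodies in a three-dimensional viscous fluid: the sharp smoothness threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the boundary smoothness at which a three-dimensional Navier--Stokes fluid with the no-slip condition prevents rigid bodies from colliding at quadratic contact. Bodies of class $C^{2,1}$, in any number and in arbitrary motion, cannot reach such a contact in finite time unless the limiting configuration is jammed. In particular, convex bodies of this class with positive curvature never collide in the whole space or above a plane.

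The smoothness assumption is optimal in the H\"older scale. For every $\gamma<1$ there is a convex body of class $C^{2,\gamma}$, with positive curvature, that hits the wall of a spherical container in finite time after being set spinning. No external force acts. The collision is driven by a suction of order $h^{-(1-\gamma)/2}$, which sliding generates in a gap of width $h$.
\end{abstract}

\maketitle

\section{Introduction and main results}

A rigid ball falling toward a plane through a viscous incompressible fluid never reaches it if the fluid adheres to both surfaces. In 2009, Hillairet and Takahashi \cite{HT09} proved this for the three-dimensional Navier--Stokes system. The drag in a gap of width $h$ has order $\dot h/h$, so closing the gap would take an infinite impulse. For a ball, the gap has the same shape at every orientation, and sliding produces no lubrication force normal to the wall. A body of general shape has neither property. To our knowledge, whether such bodies can collide in free three-dimensional motion has remained open, even for an ellipsoid above a plane. Theorem~\ref{thm:no} excludes collision at quadratic contact for any number of $C^{2,1}$ bodies, unless they jam.

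The normal force due to sliding decides how much smoothness is needed. It is at most logarithmic in $h$ when the curvature is Lipschitz. When the curvature is only H\"older continuous, it can grow like a power of $1/h$ and overcome the drag. Theorem~\ref{thm:yes} uses this force to produce a collision of a convex $C^{2,\gamma}$ body with a smooth wall, for every $\gamma<1$.

\subsection{Background and motivation}

Weak solutions of the fluid--rigid body system exist up to the first contact; see Conca, San Mart\'in, and Tucsnak \cite{CST00} and Gunzburger, Lee, and Seregin \cite{GLS00}. San Mart\'in, Starovoitov, and Tucsnak \cite{SST02} in the plane, and Feireisl \cite{F03} in space, constructed solutions that continue through possible contacts. Starovoitov \cite{S04} bounded the speed of approach by the dissipation. In three dimensions his estimate for smooth bodies reads $|\dot h|\le C\sqrt h\,\|u\|_{H^1}$, which leaves the occurrence of contact undecided.

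Hesla \cite{He04} and Hillairet \cite{H07} proved that a disk does not collide with a wall. Hillairet tested the momentum equation with an approximate Stokes flow in the gap, and this method underlies the result for a ball \cite{HT09}. Sabbagh \cite{Sa19} treated several disks, and Hillairet and Sabbagh \cite{HS23} treated several spheres in $\R^3$. Bonheure, Hillairet, Patriarca, and Sperone \cite{BHPS} studied a rotating ellipse in a planar channel. The three-dimensional no-collision theorems for this system that are known to us concern balls or motion along an axis of symmetry.

Collisions are known to occur with slip \cite{GHW15}, for a ball falling through a passage of exactly its own width \cite{HT10}, and for rough bodies. G\'erard-Varet and Hillairet \cite{GH10} found that a symmetric planar body with tip $|x_1|^{1+\alpha}$ can collide precisely when $\alpha<1/2$. For a body of revolution with tip $r^{1+\alpha}$, their drag estimate \cite{GH12} is integrable in the gap precisely when $\alpha<1$. Axial motion thus points to $C^{1,1}$ as the three-dimensional threshold. For general motion, the threshold found here is one full derivative higher.

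Cox \cite{C74} computed formally the singular Stokes forces between two general smooth surfaces. His expansion contains the coefficient of $\dot h/h$ in \eqref{eq:drag} below, together with logarithmic terms that depend on third derivatives of the surfaces.

\subsection{The no-collision theorem}

Let the container $\Omega$ be $\R^3$, a half-space, or a bounded domain, and put $S_0=\R^3\setminus\Omega$. The bodies $S_1(t),\dots,S_N(t)$ are rigid copies of the closures of fixed bounded domains. A configuration is \emph{separated} if $S_0,\dots,S_N$ are pairwise disjoint. The density $\rho$ is a positive constant in the fluid and in each body, and $\mu>0$ is the viscosity. We use $(\nabla u)_{ij}=\partial_ju_i$ and write $\|\cdot\|$ for the norm of $L^2(\R^3)$.

Let $T<\infty$ and $f\in L^1(0,T;L^2_{\rm loc})$. A \emph{weak solution} on $[0,T)$ consists of a Lipschitz motion of the bodies, separated for every $t<T$, and a divergence-free field
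\[
 u\in L^\infty(0,T;L^2(\R^3))\cap L^2(0,T;H^1(\R^3)).
\]
The field vanishes on $S_0$, equals the velocity of $S_i(t)$ on that body, and satisfies
\begin{equation}\label{eq:weak}
 \ddt\int\rho u\cdot w=\int\bigl(\rho u\cdot\partial_tw+\rho\,u\otimes u:\nabla w-\mu\nabla u:\nabla w+\rho f\cdot w\bigr)
\end{equation}
in distributions for every \emph{test field} $w$. A test field is locally Lipschitz on $[0,T)\times\R^3$, supported in a fixed ball, divergence-free, rigid on each $S_i(t)$, and zero on $S_0$. The initial velocity $u_0$ is attained in the sense that $\int\rho u\cdot w$ starts from $\int\rho u_0\cdot w$. Before contact, this is equivalent by density to the usual weak form of the Navier--Stokes equations coupled with Newton's laws. The velocities of the bodies are bounded, so the configuration has a limit as $t\uparrow T$.

A \emph{contact} is a point $P\in S_i\cap S_j$ with $i\ne j$. It is \emph{quadratic} if the gap between the two surfaces, written over their common tangent plane, has positive definite Hessian at $P$. A configuration is \emph{unjammed} if there are rigid velocity fields $\xi_1,\dots,\xi_N$ such that, with $\xi_0=0$,
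\begin{equation}\label{eq:unjam}
 (\xi_j-\xi_i)(P)\cdot n_i(P)>0\qquad\text{at every contact }P\in S_i\cap S_j .
\end{equation}
Here $n_i$ is the outer normal of $S_i$. A configuration with a single contact is always unjammed.

\begin{theorem}[No collision at $C^{2,1}$ regularity]\label{thm:no}
Let all boundaries be of class $C^{2,1}$, and consider a weak solution on $[0,T)$. If the limiting configuration at time $T$ is unjammed and all its contacts are quadratic, then it is separated.
\end{theorem}

No symmetry or smallness is assumed, and the bodies need not be convex. For convex bodies the two geometric conditions often hold automatically.

\begin{corollary}[Convex bodies]\label{cor:convex}
Let the bodies be convex and of class $C^{2,1}$, with positive principal curvatures. No weak solution reaches a contact in finite time in either of the following cases.

\emph{(i)} The container is $\R^3$ or a half-space.

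\emph{(ii)} The container is bounded and of class $C^{2,1}$. The principal curvatures of the bodies exceed the absolute values of those of $\partial\Omega$, and the sum of their diameters is less than a constant $d_\Omega>0$.
\end{corollary}

\subsection{Collision of a spinning convex body}

For $f=0$ the energy inequality is
\begin{equation}\label{eq:energy}
 \int\rho|u(t)|^2+2\mu\int_0^t\|\nabla u\|^2\le\int\rho|u_0|^2\qquad\text{for almost every }t .
\end{equation}

\begin{theorem}[Collision at $C^{2,\gamma}$ regularity]\label{thm:yes}
Let $1/2<\gamma<1$ and $\beta=(1-\gamma)/2$. Let $\Omega$ be a ball and $f=0$, with arbitrary viscosity and densities. There is a convex body of class $C^{2,\gamma}$, with positive principal curvatures and smooth except at two points, that has the following property.

For every sufficiently small $h_0>0$ there are a position of the body at distance comparable to $h_0$ from the wall and a Lipschitz initial velocity, bounded independently of $h_0$, for which a weak solution satisfying \eqref{eq:energy} reaches the wall at a time
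\[
 T\le Ch_0^{\beta}.
\]
The limiting configuration is unjammed and has exactly two contacts, both quadratic.
\end{theorem}

Thus $C^{2,1}$ in Theorem~\ref{thm:no} cannot be replaced by $C^{2,\gamma}$ for any $\gamma<1$. Initially the body only spins about a diameter of the container. The data are invariant under the half-turn about that diameter. The proof shows that every weak solution with this symmetry and with \eqref{eq:energy} obeys the same bound on $T$.

\begin{remark}[Scope]
We do not treat contacts at which the Hessian of the gap degenerates, or jammed configurations. The collision in \cite{HT10} is of the jammed kind. Theorem~\ref{thm:yes} uses two contacts to keep the body from rolling. It proves the sharpness of Theorem~\ref{thm:no}, and we make no such claim for the special geometries of Corollary~\ref{cor:convex}.
\end{remark}

\subsection{Proof strategy}

We adapt the scheme that Li and Zhang \cite{LZ26} use for the ligament between two elastic cavities. They integrate across the ligament to obtain exact balance laws and solve the resulting degenerate equation by angular modes. They then lift a singular solution to a three-dimensional dual field with a controlled error and apply reciprocity. None of their estimates is needed here. Inserting a gap flow into \eqref{eq:weak} is Hillairet's method \cite{H07}.

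In a fluid gap of width $H$, the sectional quantity is a volume flux $J$. Its exact balance law is $\Div'J=-s$, where $s$ depends only on the rigid velocities of the two bodies. The degenerate equation is the Reynolds equation $\Div'(H^3\nabla'p)=\text{constant}$. An approximate solution $p$ lifts to a test field $w$ that opens the gap, and Section~\ref{sec:dual} shows that
\[
 \ddt\int\rho u\cdot w=-\mu\int p\,s\dd x'+O\bigl(|\log h|+\|\nabla u\|^2\bigr)
\]
when $f=0$. For $C^{2,1}$ boundaries the integral on the right is $k\dot h/h+O(|\log h|)$, where $k>0$ is Lipschitz in time. Gronwall's inequality then bounds $|\log h|$ (Section~\ref{sec:no}).

For the gap $h+r^2+b\,r^{1+\gamma}x_1$, the pressure needs a correction of angular order one (Section~\ref{sec:lift}). Reciprocity with the explicit pressure of a sliding paraboloid evaluates its effect. At sliding speed $U$ the integral becomes
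\[
 \frac{3\pi}2\frac{\dot h}h+c_\gamma b\,U h^{-\beta},\qquad c_\gamma>0,
\]
up to admissible errors. Hence $h^\beta$ reaches zero after a short sliding distance. The resistance to sliding is only logarithmic, so the initial spin lasts long enough (Section~\ref{sec:yes}).

\section{The sectional flux and the dual field}\label{sec:dual}

We first record the balance law for the flux in a gap. We then lift a prescribed flux to a test field and evaluate \eqref{eq:weak} on it. Boundaries of class $C^2$ suffice in this section.

\subsection{Coordinates near a contact}

Fix a configuration $(S_i^*)$ all of whose contacts are quadratic. The contacts are isolated, hence finite in number, and exactly two of the sets meet at each. We consider a weak solution while its configuration lies in a small neighborhood $\mathcal U$ of $(S_i^*)$. Constants may depend on the shapes, the material parameters, and a bound for $\sup_t\|u\|$. They do not depend on the gaps.

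At a contact $P$, call the two sets $S_-$ and $S_+$. We use an orthonormal frame with origin $o(t)$ that is Lipschitz in $t$. It stays close to a frame at $P$ whose third axis is the outer normal of $S_-^*$. Write its coordinates as $(x',z)$, put $r=|x'|$, and let primes denote lateral components and derivatives. Fix $r_0$ small and then shrink $\mathcal U$. In $B(P,4r_0)$ the two sets are $\{z\le z_-(t,x')\}$ and $\{z\ge z_+(t,x')\}$, and no other set is present. Put $H=z_+-z_-$. Our frames will satisfy, for some $h=h(t)\in(0,1/3)$,
\begin{equation}\label{eq:gap}
\begin{gathered}
 c(h+r^2)\le H\le C(h+r^2),\qquad |z_\pm|+|\nabla'z_\pm|^2\le CH,\\
 |D'^2z_\pm|+|\partial_tz_\pm|+|\partial_t\nabla'z_\pm|\le C .
\end{gathered}
\end{equation}
The second line is automatic, since the surfaces are $C^2$ and move rigidly with bounded velocity relative to the frame.

Let $D=\{r<r_0\}$, and call $G=\{x'\in D,\ z_-<z<z_+\}$ the neck at $P$. Then
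\begin{equation}\label{eq:ints}
 \int_DH^{-1}\dd x'\le C|\log h|,\qquad \int_DH^{-1/2}\dd x'\le C .
\end{equation}
Set $\zeta=(z-z_-)/H$ and $\Theta(\zeta)=3\zeta^2-2\zeta^3$, extended by $0$ for $\zeta<0$ and by $1$ for $\zeta>1$. Between the faces, \eqref{eq:gap} gives
\begin{equation}\label{eq:zeta}
 \nabla\zeta=\frac{e_3}H+O(H^{-1/2}),\quad |D^2\zeta|\le CH^{-3/2},\quad |\partial_t\zeta|\le CH^{-1},\quad |\partial_t\nabla\zeta|\le CH^{-2}.
\end{equation}

\subsection{The balance law}

Let $u^\pm(x')=u(x',z_\pm(x'))$ be the traces on the faces. Define
\begin{align}
 J&=\int_{z_-}^{z_+}u'\dd z-\frac H2(u^++u^-)',\nonumber\\
 s&=u_3^+-u_3^--\frac12(u^+-u^-)'\cdot\nabla'(z_++z_-)+\frac H2\Div'(u^++u^-)'.\label{eq:s}
\end{align}

\begin{lemma}[Balance of the sectional flux]\label{lem:flux}
For almost every time,
\[
 \Div'J=-s,\qquad J=\frac H{12}\int_{z_-}^{z_+}\Theta''(\zeta)\,\partial_zu'\dd z,\qquad
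 \int_D\frac{|J|^2}{H^3}\dd x'\le\frac1{12}\|\nabla u\|^2 .
\]
\end{lemma}

\begin{proof}
Testing $\Div u=0$ in $G$ with functions of $x'$ gives
\[
 \Div'\int_{z_-}^{z_+}u'\dd z=-(u_3^+-u_3^-)+(u^+)'\cdot\nabla'z_+-(u^-)'\cdot\nabla'z_- .
\]
Subtracting $\Div'\bigl(\frac H2(u^++u^-)'\bigr)$ proves the first identity. Since $\Theta''=6-12\zeta$, the second follows by integration by parts in $z$. The inequality follows from Cauchy--Schwarz and $\int\Theta''(\zeta)^2\dd z=12H$.
\end{proof}

\subsection{Lifting a flux to a test field}

Fix time-independent rigid fields $\xi_1,\dots,\xi_N$, and put $\xi_0=0$. At each contact let $\xi=\xi_+-\xi_-$ be the relative field and $\sigma=\xi(o)\cdot e_3$ its opening speed. With $\nabla^\perp=(-\partial_2,\partial_1)$, consider a flux
\begin{equation}\label{eq:q}
 q=-\frac\sigma2x'+\nabla^\perp\psi(t,x'),
\end{equation}
where
\begin{equation}\label{eq:psi}
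 |\psi|+|\partial_t\psi|+|D'^2\psi|\le C,\qquad |\nabla'\psi|\le CH^{1/2},\qquad |\partial_t\nabla'\psi|\le CH^{-1/2}.
\end{equation}

\begin{lemma}[The dual field]\label{lem:dual}
There is a test field $w$ equal to $\xi_i$ on $S_i(t)$ for each $i$. Outside the necks, $w$, $\nabla w$, and $\partial_tw$ are bounded. In each neck,
\begin{equation}\label{eq:w}
 |w|\le CH^{-1/2},\qquad |\partial_tw|\le CH^{-3/2},\qquad
 \Bigl|\nabla w-\frac{\Theta''(\zeta)}{H^2}(q,0)\otimes e_3\Bigr|\le\frac CH .
\end{equation}
\end{lemma}

\begin{proof}
A rigid field $\xi$ with angular velocity $\varpi$ is the curl of
\[
 \Pi_o[\xi]=\tfrac12\xi(o)\times(x-o)-\tfrac12|x-o|^2\varpi
\]
for any point $o$. Let $\Pi_i$ be this potential for $\xi_i$, based at a fixed point. At each contact,
\[
 \Pi_o[\xi]=\Pi_+-\Pi_-+\nabla\phi
\]
for a polynomial $\phi$ whose coefficients are Lipschitz in $t$.

Choose a fixed smooth cutoff $\chi_P$ equal to one on $B(P,2r_0)$ and supported in $B(P,3r_0)$. The sets $S_i^*\setminus\bigcup_PB(P,r_0)$ are closed and pairwise disjoint. For $i\ge1$ choose $\eta_i\in C_c^\infty(\R^3)$ equal to one near the $i$th set and to zero near the others. Define
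\begin{align*}
 w={}&\curl\Bigl[\Bigl(1-\sum_P\chi_P\Bigr)\sum_{i\ge1}\eta_i\Pi_i+\sum_P\chi_P\bigl(\Pi_-+\Theta(\zeta)(\Pi_+-\Pi_-)\bigr)\Bigr]\\
 &+\sum_P\nabla\bigl(\Theta(\zeta)\bigr)\times\nabla\bigl(\chi_P(\phi+\psi)\bigr).
\end{align*}
Both lines are divergence-free. Because $\Theta'(0)=\Theta'(1)=0$, the gradient of $\Theta(\zeta)$ is locally Lipschitz and vanishes on $S_\pm$. The bracket equals $\Pi_i$ on $S_i(t)$ when $\mathcal U$ is small. Thus $w$ is a test field with the required values. At fluid points of $\operatorname{supp}\chi_P$ outside $G$ we have $H\ge c$. This gives the bounds outside the necks.

In $G$ the cutoff equals one, so
\[
 w=\xi_-+\Theta(\zeta)\xi+\Theta'(\zeta)\nabla\zeta\times\Phi,\qquad \Phi=\Pi_o[\xi]+\nabla\psi .
\]
In the frame coordinates, $e_3\times(\xi(o)\times x)=z\,\xi(o)-\sigma x$. By \eqref{eq:gap} and \eqref{eq:psi},
\[
 e_3\times\Phi=(q,0)+O(H),\qquad |\Phi|\le CH^{1/2},\qquad |\nabla\Phi|\le C,\qquad |\partial_t\Phi|\le CH^{-1/2}.
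\]
These bounds and \eqref{eq:zeta} give $|w|\le CH^{-1/2}$ and
\[
 \nabla w=\Theta''(\zeta)(\nabla\zeta\times\Phi)\otimes\nabla\zeta+O(H^{-1})
 =\frac{\Theta''(\zeta)}{H^2}(q,0)\otimes e_3+O(H^{-1}).
\]
They also bound the time derivative in the moving frame by $CH^{-3/2}$. The motion of the frame adds at most $C(|w|+|\nabla w|)\le CH^{-3/2}$.
\end{proof}

\subsection{Reciprocity}

Fix a smooth radial cutoff $0\le\chi(x')\le1$, equal to one for $r\le r_0/2$ and supported in $D$. Put $\Lambda=\sum_P|\log h_P|$, and let $B$ be a ball containing the support of $w$.

\begin{prop}[Momentum tested with the dual field]\label{prop:mom}
Suppose that at each contact there is a function $p(t,\cdot)\in C^1$ with
\begin{equation}\label{eq:p}
 |p|+\Bigl|\frac{12q}{H^3}-\nabla'p\Bigr|\le CH^{-2}\qquad\text{in }D .
\end{equation}
Then $M(t)=\int\rho u\cdot w$ is bounded and locally absolutely continuous, and
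\begin{equation}\label{eq:mom}
 \dot M=-\mu\sum_P\int_D\chi p\,s\dd x'+O\bigl(\Lambda+\|\nabla u\|^2+\|f\|_{L^2(B)}\bigr).
\end{equation}
\end{prop}

\begin{proof}
The first bound in \eqref{eq:w} gives $\|w\|\le C$. This bounds $M$ and the force term in \eqref{eq:weak}. Outside the necks the remaining terms are at most $C(1+\|\nabla u\|)$.

\smallskip\noindent\emph{The inertial terms.}
In a neck they are bounded by $C\int_G(1+|u|^2)H^{-3/2}$. The traces $u^\pm$ are bounded, so on each vertical segment
\[
 |u|^2\le C+2H\int_{z_-}^{z_+}|\partial_zu|^2\dd z .
\]
By \eqref{eq:ints}, the inertial terms are therefore at most $C(1+\|\nabla u\|^2)$.

\smallskip\noindent\emph{The viscous term.}
We have $\|H^{-1}\|_{L^2(G)}\le C|\log h|^{1/2}$. Hence \eqref{eq:w} and Lemma~\ref{lem:flux} give
\[
 \int_G\nabla u:\nabla w=\int_D\frac{12q}{H^3}\cdot J\dd x'+O\bigl(|\log h|^{1/2}\|\nabla u\|\bigr).
\]
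The field $\mathcal E=12qH^{-3}-\nabla'(\chi p)$ is $O(H^{-2})$ on all of $D$, because $H\ge c$ where $\chi\ne1$. Consequently
\[
 \Bigl|\int_D\mathcal E\cdot J\Bigr|\le\Bigl(\int_DH^3|\mathcal E|^2\Bigr)^{1/2}\Bigl(\int_D\frac{|J|^2}{H^3}\Bigr)^{1/2}\le C|\log h|^{1/2}\|\nabla u\| .
\]
Finally, $\int_D\nabla'(\chi p)\cdot J=\int_D\chi p\,s$ by the balance law. Young's inequality completes the proof.
\end{proof}

\section{Absence of collision for Lipschitz curvature}\label{sec:no}

For a quadratic gap the Reynolds equation has an explicit solution, whatever the principal curvatures. Lipschitz curvature makes this solution accurate enough for \eqref{eq:p}. It also controls the change of the drag coefficient as the bodies roll.

\begin{proof}[Proof of Theorem~\ref{thm:no}]
Suppose that the limiting configuration has a contact. Take it as $(S_i^*)$, with the fields $\xi_i$ of \eqref{eq:unjam}, and restrict to times close to $T$.

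\smallskip\noindent\emph{The frame.}
Near a contact $P$ we look for points $x_\pm\in\partial S_\pm(t)$ with opposite outer normals, such that $x_+-x_-$ is parallel to the outer normal $n$ of $S_-(t)$ at $x_-$. At $P$ the linearization of these four equations is invertible, since the contact is quadratic. The implicit function theorem gives $x_\pm$ and $n$ as $C^1$ functions of the configuration. Write $x_+-x_-=hn$. Then $h>0$ for $t<T$ and $h\to0$ as $t\uparrow T$. The velocity of $x_\pm$ differs from that of the body by a tangent vector, so
\[
 \dot h=n\cdot\bigl(u(x_+)-u(x_-)\bigr).
\]
Take $o=x_-$ and $e_3=n$, and obtain $e_1$ by projecting and normalizing a fixed vector. Then $z_-(0)=0$, $z_+(0)=h$, and $\nabla'z_\pm(0)=0$. The matrix $A=D'^2H(0)$ is uniformly positive definite, and \eqref{eq:gap} holds. Since the surfaces are $C^{2,1}$, the matrix $A$ is Lipschitz in $t$ and
\begin{equation}\label{eq:taylor}
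 H=H_0+O(r^3),\quad H_0=h+\tfrac12Ax'\cdot x',\qquad \nabla'z_\pm=D'^2z_\pm(0)x'+O(r^2).
\end{equation}
The opening speed $\sigma$ is Lipschitz in $t$, and $\sigma\ge c>0$ by \eqref{eq:unjam}.

\smallskip\noindent\emph{The dual pressure.}
Set
\[
 q=-\frac{\sigma Ax'}{\tr A},\qquad p=\frac{6\sigma}{(\tr A)H_0^2}.
\]
The linear field $q+\sigma x'/2$ has zero divergence. Thus $q$ has the form \eqref{eq:q} with a quadratic form $\psi$ whose coefficients are Lipschitz in $t$, and \eqref{eq:psi} holds. Moreover $\nabla'p=12q/H_0^3$. By \eqref{eq:taylor},
\[
 \frac{12q}{H^3}-\nabla'p=O(r^4H^{-4})=O(H^{-2}),
\]
which verifies \eqref{eq:p}.

The third component of a rigid field is affine in $x'$ and independent of $z$. Also $(u^+-u^-)'$ differs from its value at $x'=0$ by $O(r)$. Hence \eqref{eq:s} and \eqref{eq:taylor} give
\[
 s=\dot h+\ell(t)\cdot x'+O(H)
\]
for some vector $\ell(t)$. The linear term integrates to zero against the even function $\chi p$. Since $\int_{\R^2}H_0^{-2}=2\pi/(h\sqrt{\det A})$, we obtain
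\begin{equation}\label{eq:drag}
 \int_D\chi p\,s\dd x'=k\frac{\dot h}h+O(|\log h|),\qquad k=\frac{12\pi\sigma}{\tr A\,\sqrt{\det A}} .
\end{equation}
The coefficient $k$ is Lipschitz in $t$ and bounded below by a positive constant.

\smallskip\noindent\emph{The differential inequality.}
Put $Y=\mu\sum_Pk_P\log(1/h_P)-M$. As $M$ is bounded, $\Lambda\le C(Y+C)$. When $Y$ is differentiated, the terms $k_P\dot h_P/h_P$ cancel by \eqref{eq:mom} and \eqref{eq:drag}. The terms containing $\dot k_P$ are $O(\Lambda)$. Therefore
\[
 \dot Y\le C(Y+C)+C\|\nabla u\|^2+C\|f\|_{L^2(B)} .
\]
Gronwall's inequality bounds $Y$, and hence $\Lambda$, up to time $T$. This contradicts $h_P\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:convex}]
The curvature assumptions make every contact quadratic. To verify \eqref{eq:unjam} we dilate the positions of the bodies, as one does for spheres; compare \cite{HS23}. Choose an interior point $c_i$ of each body. At a contact of two bodies, convexity gives
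\[
 (c_j-c_i)\cdot n_i=(P-c_j)\cdot n_j+(P-c_i)\cdot n_i>0 .
\]
In case (i), take the constant fields $\xi_i=c_i$, with the origin on the wall if there is one. These also open the contacts with the wall.

In case (ii), choose $d_\Omega$ so that inner normals at points of $\partial\Omega$ within distance $d_\Omega$ have scalar product at least $1/2$. Treat each connected component of the union of the bodies separately. If it misses the wall, take $\xi_i=c_i$. Otherwise let $n$ be the inner normal at one of its wall contacts, and take $\xi_i=c_i+Kn$ with $K$ large.
\end{proof}

\section{The suction at a contact with H\"older curvature}\label{sec:lift}

From now on $1/2<\gamma<1$. We construct the body of Theorem~\ref{thm:yes} and compute the integral in \eqref{eq:mom} for its screw motions. The quadratic pressure no longer satisfies \eqref{eq:p}, and its correction contributes to the leading order of the suction.

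\subsection{The body and its screw motions}

Fix a unit vector $e$. Let $\sR_\vartheta$ be the rotation about the axis $\R e$, and let $\sR=\sR_\pi$ be the half-turn. Start from the unit ball, and choose $P$ on its boundary with $P\cdot e<0$ and $P\ne-e$. Take the frame at $P$ with $e_3=-P$ and with $e_1$ in the direction of $e\times P$.

Choose a nonnegative $\sR$-invariant function $g\in C_c^{2,\gamma}(\R^3)$ such that
\[
 g=r^2+r^{1+\gamma}x_1\qquad\text{near }P .
\]
We take $g$ positive on the unit sphere except at $P$ and $\sR P$, and smooth away from short normal segments through these points. For small $\delta>0$ the function $|x|^2+2\delta g$ is uniformly convex. Hence
\[
 S=\{|x|^2+2\delta g\le1\}
\]
is a convex $C^{2,\gamma}$ body with positive principal curvatures. It touches the unit sphere exactly at $P$ and $\sR P$, and it is smooth elsewhere. Near $P$ the gap is
\[
 \sqrt{1-r^2}-\sqrt{1-r^2-2\delta g}=\delta g+O(r^4),
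\]
and the gradient of the remainder is $O(r^3)$.

A dilation of space changes only the viscosity, so the radius of the container is immaterial. We dilate by the factor $\delta$ and keep the notation. The gap becomes $r^2+H_1+O(r^4)$, where
\[
 H_1=b\,r^{1+\gamma}x_1,\qquad b=\delta^{-\gamma}>0 .
\]
This configuration serves as $(S_i^*)$, with $S_-$ the exterior of the ball and $S_+$ the body. Both contacts are quadratic, and translation along $e$ opens them.

Call a weak solution \emph{symmetric} if $\sR S(t)=S(t)$ and $u(t,\sR x)=\sR u(t,x)$. The velocity of the body then has the form $\dot\lambda e+\dot\vartheta\,e\times x$. We consider such solutions with $S(t)=\sR_{\vartheta(t)}S+\lambda(t)e$, and put
\[
 h=\lambda\,e\cdot e_3,\qquad U=|e\times P|\,\dot\vartheta .
\]
For small $\lambda$, the configuration is separated exactly when $h>0$.

We attach the frame at $P$ to the body and use its image under $\sR$ at the other contact. The two necks then have the same description. In this frame $z_+$ is fixed. The wall is invariant under rotations, so $z_-(x')=z_-^*(x'+\lambda e')-h$, where $z_-^*$ is its smooth graph at $\lambda=0$. Thus \eqref{eq:gap} holds, and with $H_0=h+r^2$,
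\begin{equation}\label{eq:H}
 H=H_0+H_1+O(H_0^{3/2}),\qquad \nabla'H=\nabla'(H_0+H_1)+O(H_0).
\end{equation}

\begin{lemma}[The source for a screw motion]\label{lem:source}
For a symmetric weak solution with configuration in $\mathcal U$,
\[
 s=\dot h-\frac U2\partial_1H+O\bigl(|\dot h|H^{1/2}+H\bigr),\qquad |\dot h|\le C\sqrt h\,(1+\|\nabla u\|).
\]
\end{lemma}

\begin{proof}
Here $u^-=0$, and $s$ is linear in the velocity of the body. The translation contributes $\dot h+O(|\dot h|H^{1/2})$. The rotation is tangent to the wall, so its trace on the upper face satisfies $u_3^+=(u^+)'\cdot\nabla'z_-+O(H)$. It therefore contributes $-\frac12(u^+)'\cdot\nabla'H+O(H)$, with $(u^+)'=Ue_1+O(H^{1/2})$. This proves the expansion.

The second assertion is a case of Starovoitov's estimate \cite{S04}. To prove it, put $\chi_h=\chi(x'/\sqrt h)$. The expansion gives $\int\chi_hs=h\dot h\int\chi+O(h^{3/2})$. By Lemma~\ref{lem:flux}, the same integral equals $\int\nabla'\chi_h\cdot J=O(h^{3/2}\|\nabla u\|)$.
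\end{proof}

\subsection{The correction of angular order one}

Let $L=\Div'(H_0^3\nabla'\,\cdot\,)$ on $\R^2$. Direct differentiation gives
\begin{equation}\label{eq:barrier}
 L(x_1H_0^{-m})=x_1H_0^{1-m}\bigl[(6-8m)h+(4m^2-16m+6)r^2\bigr].
\end{equation}
For $2\le m\le7/2$ the bracket is at most $-H_0$.

\begin{lemma}[The corrected pressure]\label{lem:p1}
There is a function $p_1(h,x')$, odd in $x_1$, such that
\begin{equation}\label{eq:p1}
 Lp_1=F:=18\Div'\Bigl(\frac{H_1}{H_0}x'\Bigr)\qquad\text{in }\R^2
\end{equation}
and
\[
 |D'^jp_1|\le CH_0^{(\gamma-4-j)/2}\quad(0\le j\le3),\qquad |\partial_h\nabla'p_1|\le CH_0^{(\gamma-7)/2}.
\]
\end{lemma}

\begin{proof}
The source $F=18H_1\bigl((4+\gamma)H_0^{-1}-2r^2H_0^{-2}\bigr)$ is odd in $x_1$, and $|F|\le C|x_1|H_0^{(\gamma-1)/2}$. Solve \eqref{eq:p1} on the half-disks $\{x_1>0,\ r<R\}$ with zero boundary values. By \eqref{eq:barrier} with $m=(5-\gamma)/2$, the maximum principle bounds the solutions by $Cx_1H_0^{-m}$. Let $R\to\infty$ along a subsequence and extend the limit oddly. On disks of radius $\sqrt{H_0}/4$, the rescaled operator is uniformly elliptic and the rescaled source is bounded in $C^2$. Schauder estimates give the bounds for $D'^jp_1$.

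A solution that vanishes at infinity is unique by the maximum principle. Therefore
\[
 p_1(h,x')=h^{\gamma/2-2}p_1(1,x'/\sqrt h).
\]
In particular $\partial_hp_1$ exists, is odd in $x_1$, and vanishes at infinity. It satisfies
\[
 L\partial_hp_1=\partial_hF-3\Div'(H_0^2\nabla'p_1).
\]
The right-hand side is odd in $x_1$. It is $O(H_0^{(\gamma-2)/2})$ and its gradient is $O(H_0^{(\gamma-3)/2})$. Using the gradient bound when $|x_1|\le\sqrt{H_0}/2$ and the size bound otherwise, we find that it is $O(|x_1|H_0^{(\gamma-3)/2})$. The barrier \eqref{eq:barrier} with $m=(7-\gamma)/2$ gives $|\partial_hp_1|\le C|x_1|H_0^{(\gamma-7)/2}$. The rescaled interior gradient estimate proves the last bound.
\end{proof}

We apply Section~\ref{sec:dual} to the translation $\xi_1=e/(e\cdot e_3)$, for which $\sigma=1$. Define
\begin{equation}\label{eq:pq}
 p=p_0+p_1,\quad p_0=\frac3{2H_0^2},\qquad q=-\frac{x'}2+q_1,\quad 12q_1=H_0^3\nabla'p_1-18\frac{H_1}{H_0}x'.
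\end{equation}
By \eqref{eq:p1}, $q_1=\nabla^\perp\psi$ for a function with $\psi(h,0)=0$. Lemma~\ref{lem:p1} gives
\[
 |q_1|\le CH_0^{(1+\gamma)/2},\qquad |\nabla'q_1|\le CH_0^{\gamma/2},\qquad |\partial_hq_1|\le CH_0^{(\gamma-1)/2}.
\]
Integration along rays bounds $\psi$ and $\partial_h\psi$, so \eqref{eq:psi} holds. Since $|H_1|\le CH_0^{1+\gamma/2}$ and $\gamma>1/2$, \eqref{eq:H} yields
\[
 \frac{12q}{H^3}=\frac{12q}{H_0^3}\Bigl(1-\frac{3H_1}{H_0}+O(H_0^{1/2})\Bigr)
 =-\frac{6x'}{H_0^3}+\frac{18H_1x'}{H_0^4}+\frac{12q_1}{H_0^3}+O(H_0^{-2}).
\]
The three explicit terms add up to $\nabla'p$. Hence \eqref{eq:p} holds as well.

\subsection{The suction coefficient}

\begin{prop}[Drag and suction]\label{prop:lift}
For a symmetric weak solution with configuration in $\mathcal U$, the pressure \eqref{eq:pq} satisfies
\[
 \int_D\chi p\,s\dd x'=\frac{3\pi}2\frac{\dot h}h+c_\gamma b\,Uh^{-\beta}+O\bigl(|\log h|+\|\nabla u\|\bigr),
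\]
where, with $\mathrm B$ the beta function,
\[
 c_\gamma=\frac{18\pi}5\,\frac{1+\gamma}{1-\gamma}\,\mathrm B\Bigl(\frac{5+\gamma}2,\frac{3-\gamma}2\Bigr)>0 .
\]
\end{prop}

\begin{proof}
Insert the expansion of Lemma~\ref{lem:source}. Its remainder contributes at most
\[
 C|\dot h|h^{-1/2}+C|\log h|\le C(|\log h|+\|\nabla u\|).
\]
Since $p_1$ is odd, $\int\chi p=3\pi/(2h)+O(1)$. It remains to evaluate $\int\chi p\,\partial_1H$.

The products $p_0x_1$ and $p_1\partial_1H_1$ are odd in $x_1$. The other two products are $O(H_0^{(\gamma-3)/2})$, which is integrable at infinity because $\gamma<1$. Thus \eqref{eq:H} gives
\[
 \int_D\chi p\,\partial_1H=\int_{\R^2}\bigl(p_0\partial_1H_1+2x_1p_1\bigr)+O(|\log h|).
\]
Integration by parts gives $\int p_0\partial_1H_1=6\int H_1x_1H_0^{-3}$.

For the second term, \eqref{eq:barrier} with $m=2$ reads $L(x_1H_0^{-2})=-10x_1$. The function $x_1H_0^{-2}$ is the classical pressure under a sliding sphere \cite{OS67}. Reciprocity and \eqref{eq:p1} give
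\[
 \int2x_1p_1=-\frac15\int\frac{x_1}{H_0^2}F
 =\frac{18}5\int\frac{H_1}{H_0}\,x'\cdot\nabla'\Bigl(\frac{x_1}{H_0^2}\Bigr)
 =\frac{18}5\int H_1x_1\Bigl(\frac1{H_0^3}-\frac{4r^2}{H_0^4}\Bigr).
\]
In all these integrations by parts, the boundary terms at radius $R$ are $O(R^{\gamma-1})$. Adding the two contributions and rescaling, we get
\[
 -\frac12\int_{\R^2}\bigl(p_0\partial_1H_1+2x_1p_1\bigr)
 =\frac{12}5\int_{\R^2}\frac{H_1x_1(r^2-2h)}{H_0^4}
 =\frac{12\pi b}{5}\,h^{-\beta}\int_0^\infty\frac{y^{4+\gamma}(y^2-2)}{(1+y^2)^4}\dd y .
\]
With $a=(5+\gamma)/2$, the last integral equals
\[
 \tfrac12\mathrm B(a+1,3-a)-\mathrm B(a,4-a)=\frac12\Bigl(\frac a{3-a}-2\Bigr)\mathrm B(a,4-a)
 =\frac{3(1+\gamma)}{2(1-\gamma)}\,\mathrm B(a,4-a).\qedhere
\]
\end{proof}

\section{Collision in finite time}\label{sec:yes}

Proposition~\ref{prop:lift} forces the gap to close while the body keeps spinning. We control the spin by comparing the solution with a rotating test field, and then combine the two estimates.

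\subsection{Persistence of the spin}

Apply Lemma~\ref{lem:dual} to $\xi_1=e\times x$ with $\psi=0$. Here $\sigma=0$, so $q=0$. Average the resulting field under $\sR$ and call it $v$. At each time it is determined by the position of the body. In the necks,
\begin{equation}\label{eq:v}
 |v|\le C,\qquad |\nabla v|\le CH^{-1},\qquad |\partial_tv|\le CH^{-3/2}.
\end{equation}
The first bound follows from the second because $v$ vanishes on the wall.

We take the initial data
\[
 h(0)=h_0,\qquad \vartheta(0)=0,\qquad u_0=v(0).
\]
The velocity $u_0$ is symmetric, Lipschitz, and bounded independently of $h_0$. Consider any symmetric weak solution on $[0,T)$ with these data, $f=0$, and \eqref{eq:energy}. Then $\sup_t\|u\|$, $\int_0^T\|\nabla u\|^2$, $|\dot h|$, and $|\dot\vartheta|$ are bounded independently of $h_0$. Hence there is $t_0\in(0,1)$ such that, for small $h_0$, the configuration stays in $\mathcal U$ for $t<\min\{T,t_0\}$. For these times put
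\[
 I(t)=\int_0^t|\log h|\ \ge\ t .
\]

\begin{lemma}[Stability of the spin]\label{lem:spin}
For almost every $t<\min\{T,t_0\}$ we have $|\dot\vartheta(t)-1|^2\le CI(t)^{1/2}$.
\end{lemma}

\begin{proof}
Since $u$ vanishes on the lower face, $\|u/H\|_{L^2(G)}\le\|\nabla u\|$. By \eqref{eq:v},
\[
 \int_G\bigl(|u||\partial_tv|+|u|^2|\nabla v|\bigr)\le C\|u/H\|_{L^2(G)}\bigl(\|H^{-1/2}\|_{L^2(G)}+\|u\|\bigr)\le C\|\nabla u\| .
\]
Also $\|\nabla v\|\le C|\log h|^{1/2}$. Thus \eqref{eq:weak} gives
\[
 \Bigl|\ddt\int\rho u\cdot v\Bigr|\le C|\log h|^{1/2}(1+\|\nabla u\|).
\]
The integral of $|v|^2=|e\times x|^2$ over the body is invariant under screw motions. Hence \eqref{eq:v} and \eqref{eq:ints} give $|\ddt\int\rho|v|^2|\le C\int|v||\partial_tv|\le C$.

Now expand $\int\rho|u-v|^2$ and use \eqref{eq:energy} for the term $\int\rho|u|^2$. The initial contributions cancel because $u_0=v(0)$. Cauchy--Schwarz in time yields
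\[
 \int\rho|u(t)-v(t)|^2\le C\int_0^t|\log h|^{1/2}(1+\|\nabla u\|)\le CI(t)^{1/2}.
\]
On the body, $u-v=\dot\lambda e+(\dot\vartheta-1)e\times x$ is a sum of two orthogonal vectors. The assertion follows.
\end{proof}

\subsection{Closing of the gap}

\begin{proof}[Proof of Theorem~\ref{thm:yes}]
Fix a small $\eta\in(0,t_0)$, independent of $h_0$, and let $h_0\le\eta$. Put
\[
 T_1=\sup\{t<\min\{T,t_0\}:\ I(t)\le\eta\}.
\]
Then $T_1\le\eta$, and $h\le C\eta$ on $(0,T_1)$. By Lemma~\ref{lem:spin}, $\dot\vartheta\ge1/2$ almost everywhere on this interval if $\eta$ is small.

Let $w$ be the dual field for \eqref{eq:pq}, and let $M=\int\rho u\cdot w$. The two contacts contribute equally to \eqref{eq:mom}. Proposition~\ref{prop:lift} gives
\[
 \ddt\bigl(3\pi\mu\log h+M\bigr)\le-2\mu c_\gamma b\,Uh^{-\beta}+C|\log h|+C\|\nabla u\|^2
 \le-ch^{-\beta}+C_1\|\nabla u\|^2 .
\]
In the last step we used $U\ge|e\times P|/2$ and decreased $\eta$ to absorb the logarithm. Define
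\[
 Y=\log h+\frac1{3\pi\mu}\Bigl(M-C_1\int_0^t\|\nabla u\|^2\Bigr).
\]
Then $|Y-\log h|\le C$ and $\dot Y\le-ch^{-\beta}$. Consequently
\[
 \ddt e^{\beta Y}\le-c,\qquad \ddt e^{\beta Y/2}\le-ch^{-\beta/2}.
\]
Both exponentials are positive, so integration gives
\[
 T_1\le Ch_0^\beta,\qquad I(T_1)\le C\int_0^{T_1}h^{-\beta/2}\le Ch_0^{\beta/2}.
\]
For small $h_0$ the last quantity is less than $\eta$. Since $I$ is continuous before time $T$ and $T_1<t_0$, this forces $T_1=T$. Hence every symmetric weak solution with these data and with \eqref{eq:energy} has $T\le Ch_0^\beta$.

Lemma~\ref{lem:exist} provides such a solution that continues until the body meets the wall. Its contact time therefore satisfies the stated bound. At that time the configuration is still near $(S_i^*)$, so $h=0$. The limiting configuration is a rotation of $(S_i^*)$ about the axis, and it has the asserted properties.
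\end{proof}

\appendix
\section{Symmetric weak solutions up to contact}

We check that the Galerkin construction of weak solutions (compare \cite{CST00,GLS00}) can be carried out within the symmetric class. Write $S_{\lambda,\vartheta}=\sR_\vartheta S+\lambda e$. By convexity, the values of $\lambda$ for which $S_{\lambda,\vartheta}\subset\Omega$ form an open interval $\mathcal I$, independent of $\vartheta$.

\begin{lemma}\label{lem:exist}
Let $\lambda_0\in\mathcal I$. Let $u_0\in H_0^1(\Omega)$ be symmetric, divergence-free, and rigid on $S_{\lambda_0,0}$. There are $T\in(0,\infty]$ and a symmetric weak solution on every bounded subinterval $[0,T')$ of $[0,T)$, with these data, $f=0$, and \eqref{eq:energy}. If $T<\infty$, then $\lambda(t)$ tends to an endpoint of $\mathcal I$ as $t\uparrow T$.
\end{lemma}

\begin{proof}
\emph{A fixed space.}
Taking curls of cut-off potentials, choose symmetric divergence-free fields in $C_c^\infty(\Omega)$ that depend smoothly on $\lambda\in\mathcal I$ and equal $e$ near $S_{\lambda,0}$. Their flow from $\lambda_0$ to $\lambda$, followed by $\sR_\vartheta$, is a volume-preserving diffeomorphism $X$ of $\Omega$. It commutes with $\sR$ and is a screw motion near the body. The push-forward $v^{\lambda,\vartheta}=(DX\,v)\circ X^{-1}$ preserves symmetry, zero divergence, and rigidity on the body.

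Let $\mathcal V$ be the space of symmetric divergence-free fields in $H_0^1(\Omega)$ that are rigid on $S_{\lambda_0,0}$, and let $\mathcal H$ be its closure in $L^2$. Since $\Omega\setminus S_{\lambda_0,0}$ is a Lipschitz domain, $\mathcal V$ contains linearly independent fields $v_k\in C_c^\infty(\Omega)$ with dense span.

\smallskip\noindent\emph{Approximate solutions.}
Seek $u^m=\sum_{k\le m}a_k(t)v_k^{\lambda^m(t),\vartheta^m(t)}$, where $\dot\lambda^m$ and $\dot\vartheta^m$ are read from the rigid part of $u^m$. Impose \eqref{eq:weak} for the $m$ fields in this sum, and start from the $\rho$-orthogonal projection of $u_0$. This is a system of ordinary differential equations with a positive definite mass matrix. The density is transported by $u^m$, so testing with $u^m$ gives \eqref{eq:energy} with equality. Thus the solution exists until $\lambda^m$ leaves $\mathcal I$, and $(\lambda^m,\vartheta^m)$ is uniformly Lipschitz. Freeze these functions after that time. A subsequence converges locally uniformly to some $(\lambda,\vartheta)$. Let $T$ be the first time at which $\lambda\in\partial\mathcal I$.

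\smallskip\noindent\emph{Passage to the limit.}
Fix $T'<T$. The pullbacks of $u^m$ are bounded in $L^\infty(0,T';\mathcal H)\cap L^2(0,T';\mathcal V)$. For fixed $k$, the equation bounds the time derivative of $\int\rho u^m\cdot v_k^{\lambda^m,\vartheta^m}$. Along a diagonal subsequence, the pullbacks therefore converge weakly in $\mathcal H$ at every time. The embedding $\mathcal V\subset\mathcal H$ is compact, so they converge strongly in $L^2(0,T';\mathcal H)$. In particular $(\dot\lambda^m,\dot\vartheta^m)$ converges in $L^2(0,T')$.

The limit $u$ satisfies \eqref{eq:energy}, the initial condition, and \eqref{eq:weak} for each $v_k^{\lambda,\vartheta}$. Combinations of these fields with smooth time-dependent coefficients approximate every symmetric test field in $H^1_tL^2_x\cap L^4_tH^1_x$. The integrated form of \eqref{eq:weak} is continuous in this norm, since $u\otimes u\in L^{4/3}_tL^2_x$. Finally, $u$ and $\rho$ are symmetric, so any test field may be replaced by its average under $\sR$.
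\end{proof}

\end{document}
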